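\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}

\title{Optimal ratios for cardinality constrained submodular maximization in a single pass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study single-pass streaming algorithms that maximize a submodular function over sets of at most $k$ elements.
For monotone functions and random arrival order, Liu, Rubinstein, Vondr\'ak, and Zhao obtained the ratio $1-1/e-\eps-o_k(1)$ in $O(k/\eps)$ memory.
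We remove both error terms: for every $k$, we reach the optimal ratio $1-1/e$ with $O(k)$ memory and $O(\log 2k)$ queries per element on average.

For non-monotone functions, the same authors obtained $1/e-\eps$.
We obtain $4/9-\eps$ in polynomial time and $O_\eps(k)$ memory, and we do not need the order to be random.
In adversarial order the previous polynomial-time ratio was below $0.32$.
Finally, we prove that $4/9$ is optimal in adversarial order: beating it takes $\Omega(n)$ memory or exponentially many queries.
\end{abstract}

\section{Introduction}

Many selection tasks, such as summarizing a data set or choosing seeds in a network, ask for a few items that together maximize a function with diminishing returns.
When the items are too numerous to keep, the choice has to be made by a \emph{streaming algorithm}, which sees each item once and remembers only a small number of them.

Liu, Rubinstein, Vondr\'ak, and Zhao~\cite{LRVZ21} showed that much can be done when the items arrive in random order.
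With memory proportional to the size of the solution, one can approach $1-1/e$ for monotone functions and $1/e$ for general ones.
Their work leaves two natural questions.
Can the optimal monotone ratio be reached, or must memory grow as we approach it?
And what is the right ratio for efficient algorithms when the function is not monotone?
We answer the first question, and we answer the second for streams in arbitrary order.

\subsection{Submodular functions and the streaming model}

Let $E$ be a ground set of size $n$ and let $f:2^E\to\mathbb{R}_+$.
We write $S+e$ for $S\cup\{e\}$, $f(T|S)$ for $f(S\cup T)-f(S)$, and $x^+$ for $\max\{x,0\}$.
The function is \emph{submodular} if $f(e|S)\ge f(e|T)$ whenever $S\subseteq T$ and $e\notin T$.
It is \emph{monotone} if all marginals are non-negative.
As in~\cite{LRVZ21}, we take $f(\emptyset)=0$.\footnote{This loses no generality in Section~\ref{sec:mono}, and the proofs for Section~\ref{sec:nonmono} use only $f(\emptyset)\ge0$.}
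Given $k\le n$, the goal is to approximate
\[
\OPT:=\max_{|S|\le k}f(S)
\]
in expectation. Throughout, $O$ is a fixed optimal set.

The elements arrive one at a time, in a uniformly \emph{random order} or in a fixed \emph{adversarial order}.
The algorithm keeps a buffer of elements, and its \emph{memory} is the largest size of this buffer.
It may query $f$ on subsets of the buffer and the current element, and its output must lie in the buffer.
Our monotone algorithm queries only sets of size at most $k$ (a \emph{weak oracle}).
Our non-monotone algorithm also queries larger sets (a \emph{strong oracle}), and our lower bound allows such queries.
Ties are broken by a fixed order on $E$.

In random order we assume that $n$ is known.
The algorithm can then cut the stream into consecutive \emph{windows} $W_1,W_2,\dots$ so that each element independently falls in $W_i$ with a prescribed probability $q_i$.
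It does so by drawing the window sizes from the multinomial distribution, as in~\cite{ASS19,LRVZ21}.

\subsection{Our contributions}

For monotone functions in random order, we give a $(1-1/e)$-approximation in $O(k)$ memory for every $k$ (Theorem~\ref{thm:mono}).
The ratio is optimal by the lower bound of~\cite{LRVZ21}, and the memory is optimal up to a constant factor.
The algorithm makes $O(n\log 2k)$ queries in expectation.
This matches, in query complexity, the target of {\sc SieveStreaming} that was proposed in~\cite{LRVZ21}.

For non-monotone functions, we give a polynomial-time $(4/9-\eps)$-approximation (Theorem~\ref{thm:nonmono}).
Its memory is $O(k/\eps^3)$ in random order and $k\,2^{\poly(1/\eps)}$ in adversarial order.

On the hardness side, we show that a $(4/9+\eps)$-approximation in adversarial order needs $\Omega(n)$ memory or $e^{\Omega(k)}$ queries (Theorem~\ref{thm:hard}).
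So \emph{the optimal ratio of polynomial-time, single-pass algorithms with $O(k)$ memory is exactly $4/9$}.
Dropping either restriction helps: $0.464$ is possible offline in polynomial time~\cite{AD26}, and $1/2-\eps$ is possible in one pass with unlimited computation~\cite{AEFNS22}.

\subsection{Related work}

Table~\ref{tab:survey} lists the strongest bounds that we know of.

\begin{table}[ht]
\centering\small
\begin{tabular}{l|l|l}
 & adversarial order & random order\\ \hline
monotone & $\ge 1/2-\eps$ ($O(k/\eps)$~\cite{KMZLK19}) & $\ge 1-1/e-\eps-o_k(1)$ ($O(k/\eps)$~\cite{LRVZ21})\\
 & $\le 1/2+\eps$~\cite{FNSZ23} & $\le 1-1/e+\eps$~\cite{LRVZ21}\\
 & & {\boldmath$\ge 1-1/e$} ($O(k)$, this paper)\\ \hline
non-monotone & $\ge 0.316$ ($O(k)$~\cite{AEFNS22,AD26}) & $\ge 1/e-\eps$ ($O(k/\eps)$~\cite{LRVZ21})\\
 & {\boldmath$\ge 4/9-\eps$} ($O_\eps(k)$, this paper) & {\boldmath$\ge 4/9-\eps$} ($O(k/\eps^3)$, this paper)\\
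 & {\boldmath$\le 4/9+\eps$} (this paper) & $\le 8/17+\eps$~\cite{FK26}\\ \hline
\end{tabular}
\caption{Ratios of polynomial-time single-pass algorithms, with memory in parentheses.}
\label{tab:survey}
\end{table}

\paragraph{Algorithmic results.}
For monotone functions, thresholding gives $1/2-\eps$ in any order~\cite{BMKK14,KMZLK19}.
Agrawal, Shadravan, and Stein~\cite{ASS19} were the first to approach $1-1/e$ in random order, with memory exponential in $1/\eps$, and~\cite{LRVZ21} reduced the memory to $O(k/\eps)$.
For non-monotone functions, Alaluf et al.~\cite{AEFNS22} turn an offline ratio $\alpha$ into a streaming ratio $\alpha/(1+\alpha)-\eps$.
The offline ratio recently rose from $0.401$~\cite{BF24} to $2\sqrt3-3\approx0.464$, by work of Aggarwal and Du~\cite{AD26}.
Chen et al.~\cite{CGLSZ26} characterize the optimal offline ratio for matroid and down-closed constraints.

\paragraph{Lower bounds.}
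With unlimited computation, small memory limits the ratio to $1/2$ for monotone functions in adversarial order~\cite{FNSZ23}, and to $1/2$ for non-monotone functions even in random order~\cite{RZ22}.
With unlimited memory, polynomially many queries limit the non-monotone ratio to $8/17$~\cite{FK26}, which improves on~\cite{OV11}.
Our lower bound uses the two limitations together.

\paragraph{Submodular maximization in related models.}
In the secretary model, where decisions are irrevocable, Abdi et al.~\cite{ABHM26} obtain $1-1/e-O(\log k/\sqrt k)$ for monotone functions with $O(n)$ queries.
For general functions and large $k$ they obtain $1/e+3.5\cdot10^{-6}$.
Random-order streams with matroid constraints are studied in~\cite{NVZ26,BFLS26}.

\subsection{Overview of our techniques}

\paragraph{Main algorithmic techniques.}
We build on two ideas from~\cite{ASS19,LRVZ21}: offering stored elements again, and maintaining solutions of several sizes at once.
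With $O(k)$ memory, these ideas simulate greedy slightly more slowly than optimal elements arrive, and this is the source of the $\eps$.
We make up the time in a short first stage that runs greedy slightly \emph{too fast}.

Two effects pay for the speed.
First, an element that would have been selected in many past windows cannot have been in them, so it is more likely to arrive now.
This effect appears in the proofs of~\cite{LRVZ21} and as the eligibility time of~\cite{ABHM26}.
Second, running too fast hurts only in proportion to the number of optimal elements that we select.
Each of these shrinks the remaining optimum, which makes every later greedy step more effective.

\paragraph{Non-monotone functions.}
Like earlier streaming algorithms~\cite{AEFNS22,NVZ26,BFLS26}, we find a set $S$ whose value pays for the optimal elements that were discarded.
We also make $S$ about as small as the discarded part of $O$, so that $S$ can be forced into the solution.
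The function $g(X)=f(S\cup X)$ on the stored elements then satisfies $g(\emptyset)+\max g\gtrsim\OPT$, where the maximum is over sets that fit in the remaining budget.
We give an offline algorithm that obtains $4/9$ of this \emph{sum}.

That algorithm combines the double greedy analysis of~\cite{BFNS15} with online gradient ascent.
Using online learning in this way is not our idea: see~\cite{RW18} and especially the comparison inequalities of Aggarwal and Du~\cite{AD26}.
Their offline ratio exceeds $4/9$.
What we need is the coefficient of $g(\emptyset)$, so we prove the required inequality from scratch.

\paragraph{Hardness results.}
Our instance has a staged part, modeled on~\cite{FNSZ23}, in which optimal elements cannot be recognized until they have passed.
It ends with a hidden cut, as in~\cite{FMV11}, which cannot be found with few queries.
The two parts are coupled, in the spirit of~\cite{OV11}, so that using the cut destroys the value of the staged elements that the algorithm kept.

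\section{A $(1-1/e)$-approximation in $O(k)$ memory}\label{sec:mono}

In this section $f$ is monotone and the order is random.
For the analysis we scale $\OPT$ to $1$, assume $|O|=k$, and write $R(S)=1-f(S)$.
Proofs of the lemmas are in Appendix~\ref{app:mono}.
We first treat $k\ge k_0$, where $k_0$ is a sufficiently large absolute constant.

The algorithm works in \emph{rounds}, one for each window.
It keeps a \emph{pool} consisting of the winners of all past rounds.
The \emph{candidates} of round $i$ are the elements of $W_i$, together with each pool element independently with probability $2q_i$.
The round has a non-negative \emph{score} function on $E$, determined by the past.
An element \emph{beats} another if it has a higher score, after breaking ties.
The \emph{winner} is the best candidate, and it can be found while storing one extra element.
A round with no candidates changes nothing.

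\begin{definition}
The \emph{history} before round $i$ consists of the earlier winners and the earlier samples from the pool.
The \emph{age} $x_i(e)$ is the sum of $q_{i'}$ over the rounds $i'<i$ in which $e$ is the winner, $e$ beats the winner, or there is no winner.
\end{definition}

\begin{lemma}\label{lem:age}
Conditioned on the history before round $i$, the elements of $E$ are candidates of round $i$ independently, and $e$ is a candidate with probability at least $q_i(1+x_i(e))$.
\end{lemma}

We use the following parameters, which we have not tried to optimize:
\[
\eta=10^{-6},\quad \zeta=10^{-10},\quad M=10^{12},\quad u=\frac{1+\zeta/2}{M},\quad r=\Big\lfloor \frac k{1000}\Big\rfloor,\quad j=k-2r.
\]
The first $r$ windows have probability $1/k$, and the next $r$ have probability $1/((1+\eta)k)$.
The remaining probability is divided equally among $Mj$ windows.
Each of these has probability
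\begin{equation}\label{eq:q}
q=\frac1{Mj}\Big(\frac jk+\frac{\eta r}{(1+\eta)k}\Big)\ge\frac{1+\zeta}{Mk}.
\end{equation}
We write $j$ as a sum of \emph{block sizes}, each $\Theta(\log k)$ and at least $48\zeta^{-2}\ln k$.
For a block size $b$, let $P_t$ be the distribution of $(b-\mathrm{Bin}(Mb-t,u))^+$.

\begin{algo}[{\sc MonotoneStream}]\label{alg:mono}\leavevmode
\begin{enumerate}
\item \emph{First stage.} Let $S=\emptyset$. In each of the first $2r$ rounds, use the score $f(e|S)$ and add the winner to $S$.
\item \emph{Second stage.} For each block size $b$ in turn, set $L_0=\dots=L_b=S$ and perform the following for $t=1,\dots,Mb$. Then set $S=L_b$.
\begin{enumerate}
\item Run a round with score $\sum_{\ell=1}^bP_t(\ell)\,\big(f(L_{\ell-1}+e)-f(L_\ell)\big)^+$, and let $e^\star$ be the winner.
\item Simultaneously for all $\ell\ge1$, replace $L_\ell$ by $L_{\ell-1}+e^\star$ if this increases its value.
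\item For $\ell=1,\dots,b$ in order, replace $L_\ell$ by $L_{\ell-1}$ if this increases its value.
\end{enumerate}
\item In parallel, run the sieve of Lemma~\ref{lem:sieve}. Return the better of its output and $S$.
\end{enumerate}
\end{algo}

The sieve is essentially that of~\cite{KMZLK19}.
It handles instances in which a very small set is already good.

\begin{lemma}\label{lem:sieve}
There is a single-pass algorithm with $O(k)$ memory and $O(\log k)$ queries per element that returns value at least $0.65$ whenever some set of size at most $2r$ has value at least $0.7$.
\end{lemma}

On the other instances, the first stage falls behind greedy only to the extent that it collects elements of $O$.

\begin{lemma}\label{lem:first}
Suppose every set of size at most $2r$ has value below $0.7$.
Let $S$ be the set after the first stage and $X=|S\cap O|$. Then
\[
\E\big[R(S)(1-0.9/k)^X\big]\le(1-1/k+1/k^2)^{2r}.
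\]
\end{lemma}

The second stage uses the time that was saved.
It performs $j$ greedy steps against the remaining $k-X$ optimal elements, with almost no loss.

\begin{lemma}\label{lem:second}
Conditioned on the history of the first stage, the set $S'$ after the second stage satisfies
\[
\E[R(S')]\le\Big(1-\frac1{k-X}\Big)^jR(S)+0.003\,\frac Xk+\frac1{k^2}.
\]
\end{lemma}

For bounded $k$, we can afford an algorithm that enumerates much more.

\begin{lemma}\label{lem:small}
For every fixed $k$ there is a single-pass $(1-1/e)$-approximation in random order that uses $O_k(1)$ memory and $O_k(n)$ queries, all on sets of size at most $k$.
\end{lemma}

\begin{theorem}\label{thm:mono}
For every $k$, there is a single-pass algorithm for monotone submodular maximization in random order that returns expected value at least $(1-1/e)\OPT$.
It uses $O(k)$ memory and an expected $O(n\log 2k)$ queries to a weak oracle.
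\end{theorem}

\begin{proof}
For $k<k_0$, use Lemma~\ref{lem:small}. Otherwise use Algorithm~\ref{alg:mono}.
It has $O(k)$ rounds, and the sets in its two stages are subsets of the pool of size at most $k$.
The expected total number of candidates is $n+O(k)$, and each costs $O(\log k)$ queries.

By Lemma~\ref{lem:sieve} we may assume the hypothesis of Lemma~\ref{lem:first}, so $R(S)\ge0.3$.
Put $z=X/k\le0.002$. Since $j\ge0.998k$,
\[
\Big(\frac{1-1/(k-X)}{1-1/k}\Big)^j\le\Big(1-\frac X{k^2}\Big)^j\le e^{-0.998z}\le1-0.997z\le(1-0.9/k)^X-0.097z .
\]
We have $R(S)(1-1/k)^j\ge0.3/e>0.1$, so the term $-0.097z$ more than cancels the term $0.003z$ in Lemma~\ref{lem:second}.
By Lemma~\ref{lem:first},
\[
\E[R(S')]\le(1-1/k)^j(1-1/k+1/k^2)^{2r}+k^{-2}\le e^{-1-1/(2k)+0.003/k}+k^{-2}\le1/e. \qedhere
\]
\end{proof}

\section{A $(4/9-\eps)$-approximation for non-monotone submodular maximization}\label{sec:nonmono}

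Now $f$ need not be monotone.
We assume that $1/\eps$ is an integer and at least $8$, and we let $k^+=\lfloor(1+4\eps)k\rfloor$.
Proofs of the lemmas are in Appendix~\ref{app:nonmono}.

During the pass we store a set $H$ and a list of subsets of $H$, which we call \emph{anchors}.

\begin{definition}
The \emph{quality} of an anchor $S\subseteq H$ with $|S|\le k^+$ is
\[
f(S)+\max\{f(S\cup X): X\subseteq H,\ |S|+|X|\le k^+\}.
\]
\end{definition}

We will find an anchor of quality nearly $\OPT$, and then recover $4/9$ of its quality offline.
We describe the offline step first.

Let $g:2^U\to\mathbb{R}_+$ be submodular, with $g(\emptyset)$ possibly positive, and let $N=|U|$.
Its multilinear extension $G(x)$ is the expected value of $g$ on a set containing each $i$ independently with probability $x_i$.
Given $x\in[0,1]^U$, number the elements so that $x_1\le\dots\le x_N$, and define
\[
m_i=\begin{cases}x_i(1-x_i)&x_i\le1/2,\\ 1/4&x_i>1/2,\end{cases}\qquad p_i=\frac{m_i+x_i}{2+m_i}.
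\]
Let $a^i=(p_1,\dots,p_i,0,\dots,0)$ and $b^i=(p_1,\dots,p_i,1,\dots,1)$, and put
\[
\gamma_i=(1-p_i)\,\partial_iG(a^{i-1})+p_i\,\partial_iG(b^{i-1}).
\]

\begin{lemma}\label{lem:compare}
We have $p\le x$, and every $o\in\{0,1\}^U$ satisfies
$\ \frac94G(p)+\langle\gamma,o-x\rangle\ge G(o)+G(0)$.
\end{lemma}

Online gradient ascent makes the inner product small on average, which gives the following.

\begin{lemma}\label{lem:offline}
Given $g$ and an integer $j\ge0$, one can find in time $\poly(N,1/\eps)$ a random set $X$ with $|X|\le j$ and
$\E[g(X)]\ge(\frac49-\eps)\big(g(\emptyset)+\max_{|Y|\le j}g(Y)\big)$.
\end{lemma}

In random order, good anchors are the prefixes of a greedy solution on a small sample.
The rest of the stream is filtered against this solution, much as in~\cite{NVZ26,BFLS26}.

\begin{lemma}\label{lem:random}
Let $k\ge1/\eps$. In one random-order pass with $O(k/\eps^3)$ memory, one can compute $H$ and $O(k)$ anchors whose best quality is at least $(1-O(\eps))\OPT$ in expectation.
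\end{lemma}

In adversarial order, a single threshold may produce a set that is much too large or much too small.
We therefore try all short sequences of thresholds, organized in a tree (compare~\cite{GKRS20}).
Following~\cite{AEFNS22}, we run several disjoint copies, so that one of them does little harm to $O$.
Suppose for now that we know a value $V\ge\OPT$ and that $k\ge\eps^{-5}$. Set
\[
\beta=\lfloor\eps^5k\rfloor,\qquad L=\beta/\eps^2,\qquad \Delta=\eps V/k .
\]
A \emph{price} is one of the numbers $0,\Delta,2\Delta,\dots,8\Delta/\eps^2$.

\begin{algo}[{\sc AnchorStream}]\label{alg:anchor}
Keep $1/\eps$ copies of the tree whose nodes are the sequences of at most $2k/\beta$ prices.
Each root is \emph{closed} from the start and has the set $S_{\rm root}=\emptyset$.
\begin{enumerate}
\item When a node $v$ closes, each child $v'=(v,\lambda)$ \emph{opens} with an empty block $T_{v'}$.
\item While $v'$ is open, it adds each newly offered element $e$ to $T_{v'}$ if $f(e|S_v\cup T_{v'})\ge\lambda$.
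\item As soon as $f(T_{v'}|S_v)\ge\lambda\beta$, the node $v'$ closes with $S_{v'}=S_v\cup T_{v'}$. If $\lambda=0$, this happens immediately.
\item An arriving element is offered to all open nodes of the first copy. If none of them takes it, it is offered to the second copy, and so on.
\end{enumerate}
Return the set $H$ of all elements taken. The anchors are the sets $S_v$ of closed nodes with $|S_v|\le k^+$.
\end{algo}

Every block has at most $\beta$ elements, so the memory is $k\,2^{\poly(1/\eps)}$.

\begin{lemma}\label{lem:adv}
In any order, some anchor of Algorithm~\ref{alg:anchor} has quality at least $\OPT-23\eps V$.
\end{lemma}

To estimate $\OPT$, and to handle small $k$, we use the result of Alaluf et al.~\cite{AEFNS22} in the following form.
For fixed $\alpha,\delta>0$, an offline $\alpha$-approximation yields a single-pass $(\frac\alpha{1+\alpha}-\delta)$-approximation in adversarial order with $O(k)$ memory.
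This algorithm is deterministic if the offline one is, and it can produce its answer after any prefix of the stream.

\begin{theorem}\label{thm:nonmono}
For every fixed $\eps>0$, there is a polynomial-time single-pass $(4/9-\eps)$-approximation for maximizing a non-negative submodular function under a cardinality constraint.
It uses $k\,2^{\poly(1/\eps)}$ memory in adversarial order and $O(k/\eps^3)$ memory in random order.
\end{theorem}

\begin{proof}
If $k<\eps^{-5}$, use~\cite{AEFNS22} with exhaustive search ($\alpha=1$, $\delta=1/18$). So let $k\ge\eps^{-5}$.

We first remove the knowledge of $V$ from Algorithm~\ref{alg:anchor}.
Let $\OPT_t$ be the optimum of the first $t$ elements.
Combining~\cite{AEFNS22} with the deterministic offline $1/e$-approximation of~\cite{BF18}, we maintain a non-decreasing estimate $\nu_t$ with $\nu_t\le\OPT_t\le4\nu_t$.
For each power of two $V$, we start Algorithm~\ref{alg:anchor} at the first element $t$ with $\nu_t\ge\eps V$, and we discard it once $4\nu_t>V$.
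Only $O(\log(1/\eps))$ runs are active at any time.
Assuming $\OPT>0$, the least power of two $V\ge4\nu_n$ lies in $[\OPT,8\OPT]$, and its run is active at the end.
The prefix that this run missed has optimum at most $4\eps V$.
By subadditivity and Lemma~\ref{lem:adv}, the run has an anchor of quality $(1-O(\eps))\OPT$.
In random order we use Lemma~\ref{lem:random} instead.

For each anchor $S$, apply Lemma~\ref{lem:offline} to $g(X)=f(S\cup X)$ on $H\setminus S$, with $j=k^+-|S|$.
If $T=S\cup X$ has more than $k$ elements, replace it by a uniformly random subset $Y$ of size $k$.
For any fixed order of $T$ we have $f(Y)\ge f(\emptyset)+\sum_{e\in Y}f(e|T_{<e})$, so $\E[f(Y)]\ge f(T)/(1+4\eps)$.
The best set obtained has expected value at least $(4/9-O(\eps))\OPT$. Rescaling $\eps$ completes the proof.
\end{proof}

\section{$4/9$ hardness for non-monotone submodular maximization}\label{sec:hard}

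Proofs of the lemmas in this section are in Appendix~\ref{app:hard}.
Fix a large integer $m$, and let $b=\lfloor k/(m+1)\rfloor$ and $h=k-mb$.

The stream has $m$ \emph{stages} of at least $n/(2m)$ elements each, followed by $2h$ \emph{final} elements.
In stage $i$, a uniformly random subset $B_i$ of size $b$ is \emph{good}, and the remaining elements form $D_i$.
The final elements are split uniformly at random into halves $A$ and $A'$.
All these choices are independent.
We describe a set $T$ by the numbers
\[
y_i=\frac{|T\cap D_i|}b,\qquad w_i=\frac{|T\cap B_i|}b,\qquad s=\frac{|T\cap A|}h,\qquad t=\frac{|T\cap A'|}h .
\]
Let $g_i=\frac{32}{21}-\frac{2i}{3m}$ and $c_i=\frac12\ln(g_{i-1}/g_i)$, so that $\sum_{i=1}^mc_i=\ln\frac43$.
With $z_i=\sum_{l\le i}c_l(y_l+1)$, define
\[
\Sigma=g_0(1-e^{-z_m}),\qquad
\Gamma=\sum_{i=1}^m g_0\,e^{-z_{i-1}-c_iy_i}\big(e^{-c_iw_i}-e^{-c_i}\big),\qquad
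\Phi=\Sigma-\Gamma,\qquad \Psi=1-\Gamma .
\]
Here $\Gamma$ is the value lost by omitting good elements.
The objective equals $\Phi$ on sets with no final elements, and it is close to $\Psi$ on sets whose final elements are exactly $A$.
Precisely,
\[
f(T)=(1-s-t+\pi)\,\Phi+(s+t-2\pi)\,\Psi,\qquad
\pi=\tfrac14\Big[(s+t)^2-\big((|s-t|-\tfrac1m)^+\big)^2\Big].
\]
The function $\pi$ is the smoothing of $st$ from~\cite{FMV11}.
Let $\bar f$ be defined in the same way with $\pi$ replaced by $(s+t)^2/4$.
Then $\bar f$ does not depend on the split of the final elements, and $f(T)=\bar f(T)$ whenever $|s-t|\le1/m$.

\begin{lemma}\label{lem:valid}
The function $f$ is non-negative and submodular, $f(\emptyset)=0$, and $\OPT\ge1-1/m$.
On subsets of the first $i$ stages, $f=\bar f$, and this value does not depend on the choice of $B_i$.
\end{lemma}

\begin{lemma}\label{lem:value}
For $k$ large in terms of $m$, every $T$ with $|T|\le k$ satisfies $\bar f(T)\le\frac49+O\big(\frac1m(1+\sum_iw_i)\big)$, with an absolute implied constant.
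\end{lemma}

\begin{theorem}\label{thm:hard}
For every $\eps>0$ there is $\delta>0$ such that the following holds for all large $k$ and all $n\ge k/\delta$.
A randomized single-pass algorithm that stores at most $\delta n$ elements and makes at most $e^{\delta k}$ strong oracle queries has ratio at most $4/9+\eps$ on some non-negative submodular function and some arrival order.
\end{theorem}

\begin{proof}
Fix the coins of the algorithm, and run it with the oracle $\bar f$.
By Lemma~\ref{lem:valid}, its buffer at the end of stage $i$ is independent of $B_i$.
Its output therefore has $\E[w_i]\le 2m\delta\le1/m$, provided that $\delta\le1/(2m^2)$.
By Lemma~\ref{lem:value}, the expected $\bar f$-value of the output is at most $4/9+O(1/m)$.

This run is independent of the split into $A$ and $A'$.
By Hoeffding's inequality for sampling without replacement, any one query, or the output, has $|s-t|>1/m$ with probability at most $2e^{-\Omega(h/m^2)}$.
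Since $h=\Omega(k/m)$, a union bound shows that for small $\delta$ none of them does, except with probability $o(1)$.
In that case the run with the oracle $f$ is identical and returns the same value.
All the instances have the same optimum, which is at least $1-1/m$.
So the average ratio over the instances and the coins is at most $4/9+O(1/m)+o(1)$.
Take $m$ large.
\end{proof}

\section{Conclusion and Future Work}

We have determined two optimal ratios for single-pass algorithms with $O(k)$ memory.
For monotone functions in random order, $1-1/e$ is attained exactly.
For non-monotone functions in adversarial order, the polynomial-time threshold is $4/9$.

Several questions remain.
Our lower bound needs an adversarial order, so the best polynomial-time ratio for non-monotone functions in random order is only known to lie between $4/9$ and $8/17$.
We do not know whether $4/9-\eps$ is possible in adversarial order with $k\,\poly(1/\eps)$ memory, or with a weak oracle.
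The constants in Theorem~\ref{thm:mono} are very large and we make no claim of practicality; a version with small constants would be valuable.
Finally, it is open whether one random-order pass can approach $1-1/e$ under a matroid constraint~\cite{HMM26}.

\appendix
\section{Missing proofs from Section~\ref{sec:mono}}\label{app:mono}

\begin{proof}[Proof of Lemma~\ref{lem:age}]
A feasible history determines the score functions of the past rounds.
It occurs exactly when the following three conditions hold.
The coins produce the recorded samples from the pool.
Each element that wins for the first time in round $i'$ lies in $W_{i'}$.
No element lies in a past window whose winner it beats, or in a past window with no winner.

Apart from the coins, these are separate conditions on the windows of individual elements.
So the windows of the elements remain independent after conditioning.
An element $e$ outside the pool is conditioned only to avoid past windows of total probability $x_i(e)$.
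It therefore lies in $W_i$ with probability $q_i/(1-x_i(e))\ge q_i(1+x_i(e))$.
A pool element is a candidate with probability $2q_i\ge q_i(1+x_i(e))$, by a fresh coin.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sieve}]
Let $\sigma$ be the largest singleton value seen so far, including the current element.
Let $\nu$ be the largest value of a singleton or of a set built so far.
For each power $\tau$ of $1.1$ in $[\nu/(2k),\sigma]$, keep a set $S_\tau$, and add $e$ to it if $|S_\tau|<k$ and $f(e|S_\tau)\ge\tau$.
Return the best set.
There are $O(\log k)$ thresholds at a time, and $|S_\tau|\le\nu/\tau$, so the memory is $O(k)$.

Take $\tau\in[0.65/k,0.715/k]$.
This threshold is never discarded, because $\nu\le1$, and no element could have passed it before it was created.
If $|S_\tau|=k$, then $f(S_\tau)\ge0.65$.
Otherwise every element has marginal below $\tau$ with respect to $S_\tau$, and so $f(S_\tau)\ge0.7-2r\tau>0.65$.
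\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:first}]
Condition on the history before a round $i\le2r$, and let $S$ be the current set.
Let $\rho\in[0,1]$ be the gain in this round divided by $R(S)$, and let $I$ indicate that the winner is in $O\setminus S$.
The round multiplies $R(S)(1-0.9/k)^{|S\cap O|}$ by $1-Y$, where
\[
Y=\rho+\tfrac{0.9}k(1-\rho)I .
\]
It suffices to show that $\E[Y]\ge1/k-1/k^2$.

List $O\setminus S$ as $o_1,o_2,\dots$ from best to worst score.
Let $w_l$ be proportional to $f(o_l|S)$, with $\sum_lw_l=1$.
By submodularity and monotonicity, $w_l\le f(o_l|S)/R(S)$.

We claim that $o_l$ is a candidate with probability at least $\pi_l$, where
\[
\text{either}\quad\pi_l=\frac1k,\qquad\text{or}\quad \pi_l=\frac1{(1+\eta)k}\ \text{ and }\ w_l\le\frac{7000}k .
\]
By Lemma~\ref{lem:age}, the first alternative holds if $i\le r$ or $x_i(o_l)\ge\eta$.
Otherwise $o_l$ was beaten by the winner in at least $r-\eta k\ge r/2$ of the first $r$ rounds.
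Each of these rounds gained at least $f(o_l|S)$, so $f(o_l|S)\le2/r$.
Since $R(S)\ge0.3$, the second alternative holds.

The variable $Y$ is non-decreasing in $\rho$ and in $I$.
Hence deleting candidates from $O\setminus S$ cannot increase it, and we may assume that $o_l$ is a candidate with probability exactly $\pi_l$.

Now condition also on the candidates outside $O\setminus S$.
Let $\lambda R(S)$ be the best score among them, with $\lambda=0$ if there are none, and let $o_1,\dots,o_t$ be the elements of the list that beat all of them.
Always $Y\ge\lambda$, so assume $\lambda<1/k$.
For $l\le t$, the element $o_l$ wins with probability $p_l=\pi_l\prod_{l'<l}(1-\pi_{l'})$, and then $\rho\ge\max\{w_l,\lambda\}$. Hence
\[
\E[Y]\ge\lambda+\sum_{l\le t}p_l(w_l-\lambda)^++\frac{0.9}k\sum_{l\le t}p_l(1-w_l-\lambda).
\]
For $l>t$ we have $w_l\le\lambda$, and therefore $\frac1k=\frac1k\sum_lw_l\le\lambda+\frac1k\sum_{l\le t}(w_l-\lambda)^+$.
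Since $p_l\le1/k$, it follows that
\begin{equation}\label{eq:onestep}
\E[Y]-\frac1k\ge-\sum_{l\le t}\Big(\frac1k-p_l\Big)w_l+\frac{0.9}k\sum_{l\le t}p_l(1-w_l-\lambda).
\end{equation}

We bound the two sums.
We have $p_l\ge\pi_l-(l-1)/k^2$.
Because the $w_l$ are non-increasing, Chebyshev's sum inequality gives $\sum_{l\le t}(l-1)w_l\le t/2$.
So the first sum is at most $(7000\eta+\frac12)t/k^2=0.507\,t/k^2$.
Next, $\sum_{l\le t}p_l\ge1-e^{-t/((1+\eta)k)}\ge0.63\,t/k$ and $\sum_{l\le t}p_lw_l\le1/k$.
So the last term of~\eqref{eq:onestep} is at least $(0.55\,t-1)/k^2$.
Thus $\E[Y]\ge1/k-1/k^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:second}]
Put $O'=O\setminus S$, $k'=|O'|=k-X$, $a=1-1/k'$, and $\xi=X/k'$, so that $1+\xi=k/k'$.
Every set built in the second stage contains $S$.
Fix an order on $O$ and let $w^*(o)=f(o|O_{<o})$. These weights sum to $1$.
In a given round, call $o$ \emph{young} if its age is less than $\xi$, and let $\cE_o$ be the event that $o$ beats all other candidates.

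Consider a block of size $b$. After its $t$-th round, define
\[
\Phi_t=\sum_{\ell=0}^bP_t(\ell)\,a^{b-\ell}R(L_\ell).
\]
Then $\Phi_{Mb}=R(L_b)$.
A Chernoff bound gives $\Pr[\mathrm{Bin}(Mb,u)<b]\le e^{-\zeta^2b/16}\le k^{-3}$, so $\Phi_0\le a^bR(L_0)+k^{-3}$.

Condition on the history before round $t$, and let $L_\ell$ denote the sets at that time.
Put $\theta_\ell=f(L_\ell)-f(L_{\ell-1})$, which is non-negative by step 2(c).
Let $\mu$ be the score of the winner, or $0$ if there is none.
The distribution $P_{t-1}$ is obtained from $P_t$ by moving a $u$-fraction of the mass at each $\ell\ge1$ to $\ell-1$.
The updates in steps 2(b) and 2(c) decrease $\sum_\ell P_t(\ell)a^{b-\ell}R(L_\ell)$ by at least $a^b\mu$. Hence
\[
\Phi_t-\Phi_{t-1}\le u\sum_{\ell\ge1}P_t(\ell)\,a^{b-\ell}\big(R(L_\ell)-aR(L_{\ell-1})\big)-a^b\mu .
\]
Define $J_\ell(o)=\big(f(o|L_{\ell-1}\cup O_{<o})-\theta_\ell\big)^+$.
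The marginals in this definition, summed over $O'$, equal $f(O|L_{\ell-1})\ge R(L_{\ell-1})$. So
\[
R(L_\ell)-aR(L_{\ell-1})=\frac{R(L_{\ell-1})}{k'}-\theta_\ell\le\frac1{k'}\sum_{o\in O'}J_\ell(o).
\]
Let $y(o)=\sum_{\ell\ge1}P_t(\ell)J_\ell(o)$.
By submodularity, $y(o)$ is at most the score of $o$, and also at most $w^*(o)$.
We have shown that
\begin{equation}\label{eq:drift}
\Phi_t-\Phi_{t-1}\le\frac u{k'}\sum_{o\in O'}y(o)-a^b\mu .
\end{equation}

If $\cE_o$ fails, then $y(o)\le\mu$. Thus $y(o)\le\E[\mu]+\Pr[\cE_o]\,y(o)$.
If $\cE_o$ holds and $o$ is a candidate, then $o$ wins.
By Lemma~\ref{lem:age} these two events are independent.
The second has probability at least $q$, and at least $q(1+\xi)$ unless $o$ is young. Therefore
\[
q(1+\xi)\sum_{o\in O'}\Pr[\cE_o]\,y(o)\le\E[\mu]+q\xi\sum_{o\text{ young}}\Pr[\cE_o]\,w^*(o).
\]
Substituting into~\eqref{eq:drift} and using $u/k\le q$, we get
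\[
\E[\Phi_t-\Phi_{t-1}]\le\Big(u+\frac u{kq}-a^b\Big)\E[\mu]+q\xi\sum_{o\text{ young}}\Pr[\cE_o]\,w^*(o).
\]
By~\eqref{eq:q}, $u+u/(kq)\le\frac2M+\frac{1+\zeta/2}{1+\zeta}\le1-\zeta/4$.
This is at most $a^b$, because $b=O(\log k)$ and $k$ is large.
So the first term is non-positive.

Whenever $\cE_o$ occurs, the age of $o$ grows by $q$.
Over the entire second stage, $\cE_o$ thus occurs at most $\xi/q+1$ times while $o$ is young.
The second terms therefore have expected total at most $\xi(\xi+q)\le0.003X/k$, since $X\le0.002k$.
Chaining the bounds for the blocks, of which there are at most $k$, proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Use $m$ windows of probability $1/m$ each, where $m$ depends only on $k$ and is chosen below.
In each window, consider every non-empty multiset $\cT$ of at most $m^k$ subsets of the current pool, each of size less than $k$.
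The \emph{winner for $\cT$} is the element of the window that maximizes $\sum_{T\in\cT}f(e|T)$.
At the end of the window, add all its winners to the pool.
Finally, output the best subset of the pool of size at most $k$.
The size of the pool is bounded by a function of $k$.

The history now consists of all past winners.
For $e$ outside the pool, call a past window \emph{forbidden} if it was empty or if $e$ beats one of its winners.
Let $x_i(e)$ be the number of forbidden windows before $W_i$, divided by $m$, and set $x_i(e)=0$ for pool elements.
As in Lemma~\ref{lem:age}, conditioned on the history, the elements outside the pool are independent, and each is uniform over the windows that are not forbidden to it.

\emph{A solution made of proxies.}
We assign a \emph{proxy} in the pool to each $o\in O$, and we let $Z_i$ be the set of proxies of $O\cap(W_1\cup\dots\cup W_i)$.
If $o$ enters the pool, it is its own proxy.
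Otherwise, if $o\in W_i$, its proxy is the winner of $W_i$ for a multiset $\cT_i(o)$ that depends only on $o$ and the history before $W_i$.

We define $\cT_i(o)$ recursively.
Given that history, $Z_{i-1}$ is determined by the windows of the optimal elements outside the pool.
Place $o$ in $W_i$, place the other such elements in non-forbidden windows different from $W_i$ in every possible way, and list the resulting sets $Z_{i-1}$.
(If the list is empty, use $\{\emptyset\}$.)

Condition on the history before $W_i$, and fix $o\in O$ outside the pool.
Given $W_i\cap O=\{o\}$, the set $Z_{i-1}$ is uniform on $\cT_i(o)$ and independent of $W_i$.
On this event, the proxy of $o$ therefore has expected marginal at least that of $o$.
Let $Z^{-o}\subseteq Z_{i-1}$ consist of the proxies of the other optimal elements in earlier windows.
It is independent of the window of $o$, and it equals $Z_{i-1}$ when $o\in W_i$.
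So the event $W_i\cap O=\{o\}$ contributes to the expected gain at least
\[
\Pr[o\in W_i]\cdot\E\big[f(o|Z^{-o})\mathbf 1[W_i\cap O\subseteq\{o\}]\big]\ge\frac{1+x_i(o)}m\,\E[f(o|Z_{i-1})]-\frac2m\Pr[W_i\cap O\ne\emptyset].
\]
Optimal elements in the pool belong to $Z_{i-1}$ and have marginal zero.
Summing over $o$ and averaging over the history gives
\[
\E[R(Z_i)]\le\Big(1-\frac1m\Big)\E[R(Z_{i-1})]-\frac{\sigma_i}m+\frac{2k^2}{m^2},\qquad
\sigma_i=\sum_{o\in O}\E\big[x_i(o)f(o|Z_{i-1})\big]\ge0 .
\]
Consequently
\begin{equation}\label{eq:proxy}
\E[R(Z_m)]\le\frac1e-\frac1{em}\sum_i\sigma_i+\frac{2k^2}m .
\end{equation}
It remains to show that either $\frac1m\sum_i\sigma_i$ is bounded below independently of $m$, or a greedy solution already succeeds.

\emph{A greedy solution.}
Let $\kappa=\min\{3/4,\,1-(1-1/k)^k\}>1-1/e$, and choose a rational $\delta>0$ with $(1-2\delta)\kappa>1-1/e$.
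Put $\tau=\delta/(2k)$ and $\theta=\tau/8$, and choose $K$ with $ke^{-K\theta/k}\le\delta$.
Take $m$ large, with $\theta m/k$ an integer, and split the first $\theta m$ windows into $k$ equal groups.
Let $G_0=\emptyset$.
Obtain $G_l$ from $G_{l-1}$ by adding the pool element with the best marginal at the end of group $l$.
Let $a_l$ be the element of $O$ with the best marginal to $G_{l-1}$.
Call step $l$ \emph{rare} if $f(a_l|G_{l-1})\ge1/(4k)$ and at most $K$ elements of $E$ beat $a_l$ for $\{G_{l-1}\}$.

Suppose step $l$ is not rare.
If $f(a_l|G_{l-1})<1/(4k)$, then $f(G_{l-1})>3/4$ already.
Otherwise more than $K$ elements beat $a_l$.
Either one of them is in the pool, or each falls in group $l$ independently with probability at least $\theta/k$.
So, except with probability $e^{-K\theta/k}$, the step gains at least $R(G_{l-1})/k$.
If the probability of a rare step is at most $\delta$, we conclude that $\E[f(G_k)]\ge(1-2\delta)\kappa$, and we are done.

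Otherwise, with probability at least $\delta-k\tau=\delta/2$, some step $l$ is rare and no optimal element lies in the first $\tau m$ windows.
On this event, consider any $i$ with $\tau m/2<i\le\tau m$.
We have $Z_{i-1}=\emptyset$ and $f(a_l)\ge1/(4k)$.
All but at most $K$ of the windows strictly between $W_{\theta m}$ and $W_i$ are forbidden to $a_l$, so $x_i(a_l)\ge\tau/4$ for large $m$.
Thus $\sigma_i\ge\delta\tau/(32k)$ for $\tau m/2$ values of $i$.
For large $m$, inequality~\eqref{eq:proxy} gives $\E[R(Z_m)]\le1/e$.
\end{proof}

\section{Missing proofs from Section~\ref{sec:nonmono}}\label{app:nonmono}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Since $m_i\le x_i$, we have $p_i\le x_i$.
Let $o^i=(p_1,\dots,p_i,o_{i+1},\dots,o_N)$, and put $A_i=\partial_iG(a^{i-1})$ and $B_i=\partial_iG(b^{i-1})$.
Submodularity gives $B_i\le\partial_iG(o^{i-1})\le A_i$.
By multilinearity,
\begin{align*}
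G(a^i)-G(a^{i-1})&=p_iA_i,\\
G(b^i)-G(b^{i-1})&=-(1-p_i)B_i,\\
G(o^i)-G(o^{i-1})&\ge(1-o_i)p_iB_i-o_i(1-p_i)A_i .
\end{align*}
Add these three relations with weights $1,m_i,1$.
The right-hand side is an affine function of $o_i$ with slope $-\gamma_i$.
Its value at $o_i=x_i$ is
\[
\big(p_i-x_i(1-p_i)\big)A_i+\big((1-x_i)p_i-m_i(1-p_i)\big)B_i=\frac{m_i-x_i(1-x_i)}{2+m_i}\,(A_i-B_i)\ge0 .
\]
Summing over $i$ yields
\[
2G(p)-G(0)-G(o)+\sum_im_i\big(G(b^i)-G(b^{i-1})\big)\ge-\langle\gamma,o-x\rangle .
\]
The $m_i$ are non-negative and non-decreasing, and $G\ge0$.
Summation by parts therefore bounds the remaining sum by $m_NG(b^N)\le G(p)/4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:offline}]
Let $\nu$ be the largest value of $g$ on a set of size at most one.
If $j=0$, $N=0$, or $\nu=0$, return $\emptyset$.
Otherwise $\nu\le\max_{|Y|\le j}g(Y)$, and all values of $g$ lie in $[0,N\nu]$ by subadditivity.
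Let $P=\{x\in[0,1]^U:\sum_ix_i\le j\}$.
For any $x$, sampling one set for each partial derivative gives an unbiased estimate $\hat\gamma$ of $\gamma$ with $\|\hat\gamma\|\le N^{3/2}\nu$.

We run projected gradient ascent~\cite{Zin03} for $T=N^4/\eps^2$ steps with step size $\alpha=1/(N\nu\sqrt T)$.
That is, $x^1=0$, and $x^{t+1}$ is the Euclidean projection of $x^t+\alpha\hat\gamma^t$ onto $P$.
For $o\in P$,
\[
\|x^{t+1}-o\|^2\le\|x^t-o\|^2-2\alpha\langle\hat\gamma^t,o-x^t\rangle+\alpha^2N^3\nu^2 .
\]
Summing gives $\frac1T\sum_t\langle\hat\gamma^t,o-x^t\rangle\le N^2\nu/\sqrt T=\eps\nu$.

Let $o$ be the indicator of a best set of size at most $j$, and choose $t$ uniformly.
By Lemma~\ref{lem:compare}, the point $p$ associated with $x^t$ lies in $P$ and satisfies $\frac94\E[G(p)]\ge G(o)+G(0)-\eps\nu$.
Pipage rounding~\cite{Von13} turns any $p\in P$, in polynomial time, into a set $X$ with $|X|\le j$ and $\E[g(X)]\ge G(p)$.
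\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:random}]
Let $d=\lceil\eps k\rceil$.
The \emph{sample} consists of $k+d$ initial windows, each of probability $q=\eps/(2k)$.
Starting with $S_0=\emptyset$, obtain $S_i$ by adding to $S_{i-1}$ the element of $W_i$ with the best marginal, provided that this marginal is positive.
Let $\rho_i\ge0$ be the gain.
After the sample, store $e$ if $f(e|S_{i-1})>\rho_i$ for at least $d$ indices $i$.
The anchors are the sets $S_i$, and $H$ consists of $S_{k+d}$ and the stored elements.

Given $W_1,\dots,W_{i-1}$, each remaining element lies in $W_i$ independently with probability at least $q$.
So the expected number of remaining elements with $f(e|S_{i-1})>\rho_i$ is at most $1/q$.
The expected number of elements stored after the sample is thus at most $(k+d)/(qd)\le4k/\eps^2$.
We stop storing after $4k/\eps^3$ elements, and this limit is exceeded with probability at most $\eps$.
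Every quality is at most $4\OPT$, so the limit costs at most $4\eps\OPT$. We ignore it from now on.

Let $O'$ be the part of $O$ outside the sample, and put $A=O'\cap H$, $B=O'\setminus H$, and $S=S_{|B|+d}$.
Then $|S|+|A|\le k+d\le k^+$.
Each $o\in B$ satisfies $f(o|S)\le f(o|S_{i-1})\le\rho_i$ for more than $|B|$ indices $i\le|B|+d$.
Hence $f(o|S)\le f(S)/|B|$, and so
\[
f(S)+f(S\cup A)\ge f(S\cup O').
\]
The random set $Y=S\cup O'$ contains each element of $O$ with probability at least $1-\eps$, and each other element with probability at most $\eps$.
The Lov\'asz extension is a lower bound on the expectation of a submodular function~\cite{Lov83}:
\[
\E[f(Y)]\ge\int_0^1f\big(\{e:\Pr[e\in Y]>\theta\}\big)\,d\theta\ge(1-2\eps)f(O). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:adv}]
Let $A=O\cap H$ and $B=O\setminus H$.
Every element of $B$ was offered to every copy and rejected.

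\emph{Choosing a copy.}
Among the subsets of the elements taken by copy $i$, let $Y_i$ minimize $f(O\cup Y_i)$.
The sets $Y_i$ are disjoint, so submodularity gives $\sum_if(Y_i|O)\ge f(\bigcup_iY_i|O)\ge-f(O)$.
Hence there is a copy in which every set $Y$ of taken elements satisfies
\begin{equation}\label{eq:harmless}
f(O\cup Y)\ge(1-\eps)f(O).
\end{equation}
We work in this copy.

\emph{A walk in the tree.}
We walk down from the root and \emph{charge} each element of $B$ once.
We maintain that the current node $v$ is closed and that all uncharged elements of $B$ arrive after it closes.
Let $Q$ be $\beta$ times the depth of $v$, minus the number of elements charged so far.
While uncharged elements remain, we take the following step.
Let $\lambda=\Delta\lfloor Q^+/L\rfloor$ and $v'=(v,\lambda)$.
Let $B'$ consist of the first $L$ uncharged elements, or of all of them if fewer remain.
\begin{itemize}
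\item \emph{Success:} $v'$ closes before the last element of $B'$ arrives.
Charge $\lambda$ to each uncharged element that arrives before $v'$ closes, and move to $v'$.
\item \emph{Failure:} otherwise, charge $\lambda$ to every element of $B'$ and stay at $v$.
\emph{Record} the block $T_{v'}$ as it is when the last element of $B'$ arrives.
\end{itemize}
In both cases, each charged element was rejected by $v'$ while $v'$ was open.

\emph{The walk stays in the tree.}
We show by induction that $Q\le4\eps k$.
If this holds before a step, then $\lambda\le8\Delta/\eps^2$, because $L\ge\eps^3k/2$.
Also, $\beta$ times the depth of $v'$ is at most $k+4\eps k+\beta\le2k$. So $v'$ is a node of the tree.

Let $\varphi(Q)=\frac\Delta{2L}(Q^+)^2$.
A step changes $Q$ by some $z$ with $|z|\le L$, and $\lambda\le\varphi'(Q)\le\lambda+\Delta$.
Therefore
\[
\varphi(Q+z)-\varphi(Q)\le\lambda z+2\Delta|z| .
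\]
Over all steps so far, $\sum|z|\le3k$.
Each success raises $f(S_v)$ by at least $\lambda\beta$, so $\sum\lambda z\le f(S_v)-C$, where $C$ is the total amount charged.
Thus after every step,
\begin{equation}\label{eq:walk}
\varphi(Q)\le f(S_v)-C+6\eps V .
\end{equation}
Since $|S_v|\le2k$, subadditivity gives $f(S_v)\le2V$.
So $\varphi(Q)\le4V$, which means $(Q^+)^2\le8kL/\eps\le8\eps^2k^2$.
This completes the induction.
Every step charges an element or increases the depth, so the walk ends.

\emph{The anchor.}
Let $S=S_v$ for the last node $v$.
Then $|S|\le|B|+Q$, so $|S|+|A|\le k^+$.
Let $U$ be the union of the recorded blocks.
Each $o\in B$ was rejected with respect to a subset of $S\cup U$, so its marginal to $S\cup U$ is at most its charge.

A block recorded at price $\lambda$ was built on a subset of $S$, from elements with non-negative marginals whose total is less than $\lambda\beta$.
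Adding it to any superset of $S$ therefore gains at most $\lambda\beta$.
There are at most $k/L+1\le2k/L$ failures, so
\[
f(U|S\cup A)\le\frac{2k}L\cdot\frac{8\Delta}{\eps^2}\cdot\beta=16\eps V .
\]
Combining these facts with~\eqref{eq:harmless} and~\eqref{eq:walk}, we get
\[
(1-\eps)f(O)\le f(S\cup A\cup U\cup B)\le f(S\cup A)+16\eps V+C\le f(S\cup A)+f(S)+22\eps V. \qedhere
\]
\end{proof}

\section{Missing proofs from Section~\ref{sec:hard}}\label{app:hard}

\begin{proof}[Proof of Lemma~\ref{lem:valid}]
We regard all functions as defined for real $y_i\ge0$ and $w_i,s,t\in[0,1]$.
Call a function \emph{diminishing} if each of its partial derivatives is non-increasing in every variable.
Such a function induces a submodular set function.

Each term of $\Gamma$ is a product of non-negative, non-increasing, convex functions of distinct variables.
So $\Psi$ is non-decreasing and diminishing.
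The same is true of $\Sigma$.
Hence $\Phi=\Sigma+\Psi-1$ is diminishing, and $\Phi-\Psi$ is non-decreasing.
Writing $\Sigma=\sum_ig_0(e^{-z_{i-1}}-e^{-z_i})$, we obtain
\begin{equation}\label{eq:phi}
\Phi=\sum_{i=1}^mg_0\,e^{-z_{i-1}}\big(1-e^{-c_i(y_i+w_i)}\big)\ge0 .
\end{equation}
The function $\Gamma$ is largest at the origin, where it equals $g_0/4$. Therefore
\[
2\Psi-\Phi=2-\Sigma-\Gamma\ge2-\tfrac54g_0>0 .
\]

We have $st\le\pi\le(s+t)^2/4$, so the coefficients $1-s-t+\pi$ and $s+t-2\pi$ are non-negative.
Thus $f\ge0$, and $f$ is diminishing in $(y,w)$ for fixed $(s,t)$.
The derivative $\pi_s=\partial\pi/\partial s$ is the median of $t-\frac1{2m}$, $\frac{s+t}2$, and $t+\frac1{2m}$.
It lies in $[0,1]$ and is non-decreasing in $s$ and $t$. Now
\[
\partial_sf=\Psi-\Phi-\pi_s(2\Psi-\Phi)=-(1-\pi_s)(\Phi-\Psi)-\pi_s\Psi .
\]
The first expression is non-increasing in $s$ and $t$.
The second shows that the mixed derivatives of $f$ in $s$ and any $y_i$ or $w_i$ are non-positive.
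The same holds for $t$ by symmetry, so $f$ is diminishing.

The set $A\cup B_1\cup\dots\cup B_m$ has size $k$.
On it, $\Psi=1$, $s+t=1$, and $\pi\le1/(2m)$, so its value is at least $1-1/m$.
Finally, on subsets of the first $i$ stages, $f=\bar f=\Phi$.
The terms of~\eqref{eq:phi} after the $i$-th vanish, and the others depend on stage $i$ only through $y_i+w_i$.
In particular, $f(\emptyset)=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:value}]
With $\theta=1-(s+t)/2\in[0,1]$, we have
\[
\bar f=\theta^2\Phi+2\theta(1-\theta)\Psi=2\theta\Psi-\theta^2(2\Psi-\Phi).
\]
Since $\partial_{w_i}\Phi=\partial_{w_i}\Psi\le g_0c_i=O(1/m)$, it suffices to treat $w=0$.
The size constraint gives $\sum_iy_i\le k/b\le m+2$.

Put $Z_i=\sum_{l\le i}c_l(y_l-1)$.
Then $g_0e^{-z_i}=g_ie^{-Z_i}$, $e^{-Z_i}\le4/3$, and $|Z_i|=O(1)$.
Let $\bar Z$ be the average of $Z_1,\dots,Z_m$, and let $1+d$ be the average of $e^{-Z_1},\dots,e^{-Z_m}$.
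Thus $-1<d\le1/3$.
Both $g_ic_i$ and $g_i(e^{c_i}-1)$ equal $\frac1{3m}+O(m^{-2})$. Hence
\begin{equation}\label{eq:gamma}
\Gamma=\sum_ig_i(e^{c_i}-1)e^{-Z_i}=\frac{1+d}3+O(1/m).
\end{equation}
Summation by parts and the size constraint give
\[
g_mZ_m+\tfrac23\bar Z=\sum_ig_i(Z_i-Z_{i-1})+O(1/m)=\sum_ig_ic_i(y_i-1)+O(1/m)\le O(1/m).
\]
By Jensen's inequality, $-\bar Z\le\ln(1+d)$.
Also $\ln(1+d)\le d-\frac38d^2$ on $(-1,\frac13]$: the difference vanishes at $0$, and its derivative $d\,(\frac1{1+d}-\frac34)$ has the sign of $d$ on $(-1,\frac13)$.
Using $e^{-Z_m}\ge1-Z_m$ and $g_0-g_m=2/3$, we obtain
\begin{equation}\label{eq:sigma}
\Sigma=g_0-g_me^{-Z_m}\le\tfrac23+g_mZ_m\le\tfrac23+\tfrac23d-\tfrac14d^2+O(1/m).
\end{equation}
By~\eqref{eq:gamma} and~\eqref{eq:sigma}, up to errors of $O(1/m)$,
\[
\Psi=\tfrac23(1-d/2),\qquad 2\Psi-\Phi=2-\Sigma-\Gamma\ge(1-d/2)^2 .
\]
With $\tau=\theta(1-d/2)$, we conclude that $\bar f\le\frac43\tau-\tau^2+O(1/m)\le\frac49+O(1/m)$.
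\end{proof}

\end{document}
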